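\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[a4paper]{geometry}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{theorem*}{Theorem}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\cB}{\mathcal B}
\newcommand{\cR}{\mathcal R}
\newcommand{\cD}{\mathcal D}
\newcommand{\Sch}{\mathscr S}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{Overlapping Schwarz methods along rays solve nontrapping Helmholtz problems in polylogarithmic parallel time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study additive Schwarz preconditioners for the Helmholtz equation in $\R^d$ with large wavenumber $k$ and variable wave speed. One-level and sweeping methods with wavelength-sized subdomains take about $k$ sequential steps. We remove this bottleneck by using subdomains in phase space, namely cells and tubes around geometric-optic rays. Each subdomain problem is a scalar equation or a one-dimensional Poisson problem. All of them are solved simultaneously, and there is no global coarse problem.

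For a wave speed of class $C^s$, $0<s\le2$, and a spectral discretisation with $N$ unknowns, we prove that the preconditioned conjugate-gradient method converges in $O(\rho\,k^{(2-s)/(2+s)})$ iterations. Here $\rho$ is the norm of the solution operator relative to its nontrapping size. Each iteration takes $O(N\log N)$ work and $O(\log N)$ parallel time. Nontrapping problems with $C^{1,1}$ wave speed are therefore solved with $O(k^d\log k)$ work in $O(\log^2k)$ parallel time, including the set-up and whatever caustics are present. A multilevel version keeps the same parallel time and reduces the work in rougher media. For Lipschitz wave speeds with $\rho=O(1)$ it takes time $O(k^{1/3}\log k)$ and almost-linear work.
\end{abstract}

\section{Introduction}

\subsection{Informal description of the problem}

Let $d\ge2$ and $k\gg1$. Given a wave speed $c$ that equals one outside a compact set, and a compactly supported $f\in L^2(\R^d)$, we wish to compute the outgoing solution of
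\begin{equation}\label{eq:H}
-k^{-2}\Delta u-c^{-2}u=f\ \text{ in }\R^d,\qquad
\partial_{|x|}u-iku=o\big(|x|^{(1-d)/2}\big)\ \text{ as }|x|\to\infty .
\end{equation}
Volume discretisations of \eqref{eq:H} have $N\gtrsim k^d$ unknowns. We measure a solver by its \emph{work}, which is the total number of operations, and by its \emph{parallel time}, which is the length of the longest chain of operations that depend on each other.

For Poisson's equation, multilevel additive Schwarz methods have almost-linear work and polylogarithmic parallel time \cite{TW}. This paper asks whether the same is possible for \eqref{eq:H} as $k\to\infty$.

\subsection{Context: the parallel time of domain-decomposition methods}

Galkowski, Gong, Graham, Lafontaine, and Spence \cite{GGGLS} analysed overlapping Schwarz methods with perfectly-matched layers for smooth nontrapping $c$. They proved that the parallel method has error $O(k^{-\infty})$ after a number of iterations bounded by the number of subdomains that a ray can meet. Their subdomains have fixed size, so each local problem still has $\gtrsim k^d$ unknowns. If the subdomains are shrunk to the scale of the wavelength, then a ray meets about $k$ of them. The large experiments in \cite{X1,X2} indeed show iteration counts and run times that grow linearly in $k$, and parallel time $O(k)$ is the stated target of \cite{X2}.

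The other standard approaches meet similar obstacles.
\begin{itemize}
\item Sweeping methods \cite{EY,CX,LJ} visit the subdomains in order. The parallel variant \cite{Lsw} has an empirical run time of $O(k\log k)$ in two dimensions.
\item Two-level methods can have $k$-independent iteration counts, but their coarse problem is again a large Helmholtz problem; see \cite{GST} and the discussion in \cite[\S1]{X2}.
\item Nested dissection can be run in polylogarithmic time \cite{PR}, but with classical matrix multiplication its work is of order $k^{3(d-1)}$.
\end{itemize}

Several solvers use rays, beginning with the wave-ray multigrid method of Brandt and Livshits \cite{BL}. The closest precursor of our method is that of Stolk \cite{St}. He preconditioned the Helmholtz operator by diagonal scaling in a frame of WKB waves, and observed $k$-independent iteration counts with a high cost per iteration. Liu, Song, Burridge, and Qian \cite{LSBQ} apply an asymptotic Green's function quickly and in parallel, assuming an analytic medium without caustics. Chaumont-Frelet, Dolean, and Ingremeau \cite{CDI} approximate solutions by about $k^{d-1/2}$ coherent states; this is the dimension of our coarse space when $c\in C^{1,1}$.

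We know of no published method that is proved to combine almost-linear work with parallel time $k^{a}$, for any $a<1$, in general nontrapping media.

\subsection{Informal description of the main results}

\begin{theorem*}[Informal summary of Theorems \ref{thm:pde}--\ref{thm:multi}]
Suppose that $c\in C^s$ and that the solution operator satisfies the nontrapping bound. Then an additive Schwarz method solves \eqref{eq:H} to any fixed accuracy at the following cost, where $\delta>0$ is arbitrary.
\begin{center}\upshape
\begin{tabular}{l|l|l}
wave speed & parallel time & work\\ \hline
$C^{1,1}$ $(s=2)$ & $\log^2k$ & $k^d\log k$\\
$C^{1,s-1}$, $1<s<2$ & $k^{(2-s)/(2+s)}\log k$ & $k^{d+\delta}$\\
Lipschitz $(s=1)$ & $k^{1/3}\log k$ & $k^{d+\delta}$\\
$C^{0,s}$, $1/2\le s<1$ & $k^{(2-s)/(2+s)}\log k$ & $k^{d+1-s+\delta}$
\end{tabular}
\end{center}
\end{theorem*}

We note three features of these results.
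\begin{itemize}
\item Geometric optics is used only to build a preconditioner. The iteration converges to the solution of the discrete problem, and there is no asymptotic error.
\item No assumption is made on the rays. Trapping affects the bounds only through the norm of the solution operator.
\item The constants depend on $c$ only through its $C^s$ norm and its upper and lower bounds. The medium may therefore depend on $k$.
\end{itemize}

\subsection{Definition of the Schwarz method}\label{sec:def}

\subsubsection{Assumptions and notation}

Let $\hbar:=k^{-1}$, $q:=c^{-2}-1$, and $B_R:=\{|x|<R\}$. We assume that $q$ and $f$ are supported in $\overline{B_{1/2}}$, which is a choice of length scale. We also assume that, for some $0<s\le2$,
\[
c^{-2}\ge c_0>0\qquad\text{and}\qquad \|q\|_{C^s}\le M_0 .
\]
Here $C^s$ means $C^{0,s}$ if $s\le1$ and $C^{1,s-1}$ if $s>1$. Put
\[
\sigma:=\frac{2-s}{2+s},\qquad s':=\min(s,1),\qquad P_0:=-\hbar^2\Delta-1,\qquad P:=P_0-q .
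\]
Let $R$ be the solution operator of \eqref{eq:H}, let $R_0$ be that for $c\equiv1$, and set
\[
\rho:=1+\hbar\,\|R\|_{L^2(B_1)\to L^2(B_1)} .
\]
Then $\rho$ is bounded as $k\to\infty$ if $c$ is $C^{1,1}$ and nontrapping \cite{GSW}. It is also bounded, with no smoothness assumption, if $c^{-2}$ is nondecreasing in the radial direction \cite{GPS}.

The constants in $\lesssim$, $\asymp$, and $O(\cdot)$ depend only on $d,s,c_0,M_0$, and on auxiliary parameters such as $\delta$ or an order of differentiation. We always assume that $k\ge k_0$, with $k_0$ depending on the same quantities. For positive operators, $A\simeq A'$ means that $\ip{Au}{u}\asymp\ip{A'u}{u}$ for all $u$.

We work on $\T:=\R^d/(2\pi\Z)^d$, which contains $B_3$. The norm and inner product of $L^2(\T)$ are $\|\cdot\|$ and $\ip\cdot\cdot$, the latter being linear in its first argument. We write
\[
\|u\|_{H^1_\hbar}^2:=\|u\|^2+\|\hbar\nabla u\|^2,\qquad \|u\|_\lambda^2:=\|Pu\|^2+\lambda^2\|u\|^2 .
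\]

Arithmetic operations, rounding, exponentials, and memory accesses have unit cost, and several processors may read the same location. Arithmetic is exact. The cut-offs $\zeta$ and $\hat\phi$ below are built from $e^{-1/t}$, so they and their derivatives can be evaluated in $O(1)$ operations.

\subsubsection{The linear system}

We use the periodised Lippmann--Schwinger equation of Vainikko \cite{Va}, which imposes the radiation condition exactly. Let $\Phi$ be the convolution kernel of $R_0$. Fix $\kappa\in C_c^\infty(B_3)$ with $\kappa=1$ on $B_2$, and let $K$ be convolution with $\kappa\Phi$ on $\T$. Define
\[
V:=\operatorname{span}\{e^{im\cdot x}: m\in\Z^d,\ |m|_\infty\le n\},\qquad N:=\dim V,
\]
and let $\Pi$ be the orthogonal projection onto $V$. The discrete problem is to find $u_n\in V$ with $u_n-K\Pi(qu_n)=K\Pi f$. We multiply this equation by the invertible Fourier multiplier $W:=P_0-i\hbar$ and write it as
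\begin{equation}\label{eq:sys}
Au_n=WK\Pi f,\qquad A:=W(I-K\Pi q)|_V .
\end{equation}
A related multiplication underlies the preconditioner of \cite{Yi}. The input to the solver consists of point values of $q$ and the Fourier coefficients of $q$, $f$, and $\kappa\Phi$ with $|m|_\infty\le2n$. Both $A$ and $A^*$ can be applied by the FFT with work $O(N\log N)$ in time $O(\log N)$.

\subsubsection{The scales and the smoothed medium}

Define
\begin{equation}\label{eq:scales}
\ell:=\frac{2\pi}{\lceil2\pi k^{2/(2+s)}\rceil},\qquad \theta:=\frac\hbar\ell,\qquad
\gamma:=\hbar k^{\sigma}\asymp\theta^2\asymp\ell^s,\qquad \tau:=\frac\hbar\gamma\asymp\frac\ell\theta .
\end{equation}
When $s=2$ we have $\ell\asymp\theta\asymp\hbar^{1/2}$, $\gamma=\hbar$, and $\tau=1$.

Fix $\zeta\in C_c^\infty((-1,1)^d)$ whose integer translates sum to one. For $\mu\in\Z^d$, let $q^\mu$ be the affine function that agrees with the periodic function $q$ at $\ell\mu$ and at $\ell(\mu+e_i)$, $1\le i\le d$. Set
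\[
q_\ell(x):=\sum_\mu\zeta(x/\ell-\mu)\,q^\mu(x),\qquad P_\ell:=P_0-q_\ell,\qquad p(x,\xi):=|\xi|^2-1-q_\ell(x).
\]

\subsubsection{The fine subdomains: cells in phase space}

For $z=(x,\xi)\in\T\times\R^d$ and $a$ in the Schwartz space $\Sch(\R^d)$, define the wave packet
\[
G_z[a](y):=\ell^{-d/2}\sum_{y'\in y+(2\pi\Z)^d}e^{i\xi\cdot(y'-x)/\hbar}\,a\Big(\frac{y'-x}{\ell}\Big).
\]
Write $\hat a(\omega):=\int e^{-i\omega\cdot w}a(w)\,dw$. Fix $\phi$ such that $\hat\phi\in C_c^\infty((-1,1)^d)$ is real and $\sum_{\nu\in\Z^d}\hat\phi(\omega-\nu)^2=1$. Let
\[
g_z:=G_z[\phi],\qquad Z:=(\ell\Z^d\times\theta\Z^d)\cap(\T\times\R^d),\qquad \lambda_z:=\big(p(z)^2+\theta^2\big)^{1/2}.
\]
The fine subspaces are the spans of the individual $g_z$, $z\in Z$. We measure distances in phase space in units of cells:
\[
\dist(z,z'):=|x-x'|_\T/\ell+|\xi-\xi'|/\theta .
\]

\subsubsection{The coarse subdomains: ray tubes}

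The definition involves constants $b,c_1,\Lambda,\epsilon_0>0$, with $1/\epsilon_0$ an integer, that are fixed in \S\ref{sec:rays}. Put
\[
t_0:=c_1\tau,\qquad \tau_1:=2\pi/\lceil2\pi/(bt_0)\rceil .
\]
Let $\cR$ be the set of triples $r=(i,x^0,\xi^0)$ with $1\le i\le d$, $x^0\in\T$, and
\[
x^0_i\in\tau_1\Z,\quad x_j^0\in\epsilon_0\ell\Z\ \ (j\ne i),\quad \xi^0\in\epsilon_0\theta\Z^d,\quad |\xi_i^0|\ge b,\quad |p(x^0,\xi^0)|\le\Lambda\theta .
\]
For $r\in\cR$, let $z_r(t)=(x_r(t),\xi_r(t))$ and $\alpha_r(t)$ solve
\begin{equation}\label{eq:ray}
\dot x=2\xi,\qquad\dot\xi=\nabla q_\ell(x),\qquad\dot\alpha=2|\xi|^2-p(x,\xi),
\end{equation}
with initial values $(x^0,\xi^0)$ and $0$. For $a\in H^1_0(-t_0,t_0)$, define
\[
g_r(t):=e^{i\alpha_r(t)/\hbar}g_{z_r(t)},\qquad E_ra:=\frac1\ell\int_{-t_0}^{t_0}a(t)g_r(t)\,dt .
\]
Let $X\subset H^1_0(-t_0,t_0)$ be the space of continuous piecewise-linear functions on $\lceil2t_0/\ell\rceil$ equal intervals. The coarse subspaces are the spaces $E_rX$. There are $O(k^{d-1}/\tau)$ of them, and their total dimension is $O(k^d\theta)$.

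\subsubsection{The preconditioner}

Given $F\in L^2(\T)$, solve for each $r\in\cR$ the one-dimensional Poisson problem
\begin{equation}\label{eq:1d}
a_r\in X,\qquad\frac{\hbar^2}{\ell}\int_{-t_0}^{t_0}a_r'\,\overline{a'}\,dt=\ip{F}{E_ra}\quad\text{for all }a\in X .
\end{equation}
Then set
\begin{equation}\label{eq:B}
\cB F:=\sum_{z\in Z}\lambda_z^{-2}\ip{F}{g_z}g_z+\sum_{r\in\cR}E_ra_r .
\end{equation}
The discrete preconditioner $B$ is a sparse approximation of $\Pi\cB|_V$, constructed in \S\ref{sec:cost}. The solver is the conjugate-gradient (CG) method applied to the normal equations of \eqref{eq:sys}, with preconditioner $B$ and initial guess zero. We call its iterates $u^j$.

\subsection{Statement of the results about the two-level method}

\begin{theorem}[The preconditioner at the PDE level]\label{thm:pde}
On $L^2(\T)$ we have $\cB\simeq(P^2+\gamma^2)^{-1}$.
\end{theorem}

The accuracy of the discretisation is governed by
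\[
\eta:=\Big(\frac kn\Big)^2\Big(\frac1{k\rho}+\frac{k\rho}{n^{2s'}}\Big).
\]

\begin{theorem}[The linear system]\label{thm:disc}
There exist $C_0,\eta_0>0$ such that the following holds if
\begin{equation}\label{eq:res}
n\ge C_0k\qquad\text{and}\qquad\eta\le\eta_0 .
\end{equation}
With $P_n:=\Pi P|_V$,
\begin{equation}\label{eq:equiv}
\rho^{-1}\big(\|P_nv\|+\hbar\|v\|\big)\lesssim\|Av\|\lesssim\|P_nv\|+\hbar\|v\|\qquad\text{for all }v\in V .
\end{equation}
Moreover, $\|u-u_n\|_{L^2(B_1)}\lesssim\eta\,k\rho\|f\|$.
\end{theorem}

Since $k\rho\|f\|$ is the natural size of $u$, the number $\eta$ is a relative error. If $\rho\lesssim1$ and $s\ge1/2$, then \eqref{eq:res} holds with $N\asymp k^d$.

\begin{theorem}[The two-level solver]\label{thm:two}
Assume \eqref{eq:res}, and let $0<\varepsilon\le1/2$.
\begin{enumerate}
\item[(i)] The preconditioner $B$ can be set up with work $O(N)$ in time $O(\log^2N)$.
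\item[(ii)] Each CG iteration takes work $O(N\log N)$ and time $O(\log N)$.
\item[(iii)] After $j=O(\rho k^\sigma\log(1/\varepsilon))$ iterations,
\begin{equation}\label{eq:err}
\|A(u_n-u^j)\|\le\varepsilon\|Au_n\|\quad\text{and}\quad\|u-u^j\|_{L^2(B_1)}\lesssim(\eta+\varepsilon)\,k\rho\|f\| .
\end{equation}
\end{enumerate}
\end{theorem}

\begin{corollary}[Nontrapping media]\label{cor}
Let $c\in C^{1,1}$ be nontrapping. Then an approximation to $u$ with error $O(\varepsilon+k^{-1})\,k\|f\|$ in $L^2(B_1)$ can be computed with work $O(k^d\log k\,\log(1/\varepsilon))$ in time $O(\log^2k+\log k\,\log(1/\varepsilon))$. Here the constants also depend on the bound for $\rho$.
\end{corollary}

This is the case $s=2$, $\rho\lesssim1$, $n=\lceil C_0k\rceil$ of Theorem \ref{thm:two}.

\subsection{Statement of the result about the multilevel method}

\begin{theorem}[The multilevel solver]\label{thm:multi}
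Assume \eqref{eq:res}, and let $\delta>0$ and $0<\varepsilon\le1/2$. There is a preconditioner with which CG reaches \eqref{eq:err} with work
\[
O\big(\rho\,k^{1-s'+\delta}N\log N\,\log(1/\varepsilon)\big)
\]
in time
\[
O\big(\log^2N+\rho\,k^{\sigma}\log N\,\log(1/\varepsilon)\big).
\]
Both bounds include the set-up.
\end{theorem}

\begin{remark}[What is not proved]
We do not treat obstacles, jumps in $c$, or finite-element discretisations. The model of computation ignores rounding errors and the physical cost of communication. We do not claim that the exponent $\sigma$ is optimal for $s<2$. For $s<1/2$ the theorems remain valid, but \eqref{eq:res} forces $N\gg k^d$.
\end{remark}

\section{Outline of how the main results are proved}

\subsection{Reduction to a positive-definite operator}

By \eqref{eq:equiv}, $A^*A$ is equivalent to $P_n^2+\hbar^2$ up to a factor $\rho^2$. The global behaviour of the rays and the radiation condition enter the analysis only here. It remains to precondition the positive operator $P^2+\hbar^2$, and for this the classical theory of additive Schwarz methods is available. We need the subspaces to be almost orthogonal in the energy norm, and we need every function to have a stable decomposition.

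\subsection{Where the exponent comes from}

A packet of width $\ell$ that is moved along a ray without change of shape solves $i\hbar\partial_tg=Pg$ up to two errors. Diffraction contributes $(\hbar/\ell)^2$, and the failure of $q$ to be affine contributes $\ell^s$. The choice \eqref{eq:scales} makes both equal to $\gamma$. This construction goes back to C\'ordoba and Fefferman \cite{CF}. Its use for $C^{1,1}$ coefficients is due to Smith \cite{Sm}, and the exponent $\sigma$ is the one in Tataru's Strichartz estimates for $C^s$ coefficients \cite{Ta1,Ta2}.

Integrating by parts in $t$ then shows that $P$ acts on the amplitude $a$ of $E_ra$ as $-i\hbar\,d/dt$. This explains the local problems \eqref{eq:1d}. The packets keep their shape, so nothing degenerates at a caustic.

\subsection{The stable decomposition}

The main difficulty is that the packets are not orthogonal. An expansion in them that is accurate in $L^2$ need not be accurate in the energy norm, in which a typical packet has size $\theta$ rather than $\gamma$.

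We avoid constructing such an expansion explicitly. Let $S$ be the frame operator of the moving packets. Since the packets move with the flow, $[P_\ell,S]=O(\gamma)$. After a correction away from the characteristic set, $S$ is invertible on $L^2$, and its inverse has the same commutator bound. The inverse is therefore bounded in the energy norm. So any sufficiently dense, evenly spread family of rays gives a stable decomposition.

\subsection{The multilevel method}

The part of $q$ at length scale $\ell_j$ has size $\ell_j^s$, so an iterative method needs to apply it about $k\ell_j^s$ times. Near the characteristic set it can be applied using only $k^{d-1}/\ell_j$ packets. The product of these numbers is at most $k^{d+1-s'}$. Nested Chebyshev iterations, as in the algebraic multilevel iteration of Axelsson and Vassilevski \cite{AV}, turn this count into an algorithm.

\section{Preliminary results for wave packets}\label{sec:packets}

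In this section $\ell$ is any number with $2\pi/\ell\in\Z$ and $\hbar\le\ell\le\hbar^{2/(2+s)}$, and $\theta:=\hbar/\ell$. Thus
\begin{equation}\label{eq:ineq}
\ell\le\theta\le1\qquad\text{and}\qquad\ell^s\le\theta^2 .
\end{equation}

\begin{lemma}[The smoothed medium]\label{lem:smooth}
We have $|q-q_\ell|\lesssim\ell^s$, $|\nabla q_\ell|\lesssim1+\ell^{s-1}$, and $|\partial^\beta q_\ell|\lesssim\ell^{s-|\beta|}$ for $|\beta|\ge2$. In particular, $\ell^{|\beta|}|\partial^\beta q_\ell|\lesssim\theta$ for $|\beta|\ge1$.
\end{lemma}

\begin{proof}
Within distance $O(\ell)$ of $\ell\mu$ we have $|q-q^\mu|\lesssim\ell^s$, and also $|\nabla q^\mu|\lesssim1+\ell^{s-1}$. Hence, for $|\mu'-\mu|\lesssim1$, the affine function $q^{\mu'}-q^\mu$ is $O(\ell^s)$ there and has gradient $O(\ell^{s-1})$. Now differentiate
\[
q_\ell=q^\mu+\sum_{\mu'}\zeta(\cdot/\ell-\mu')\,(q^{\mu'}-q^\mu).
\]
The last assertion follows from \eqref{eq:ineq}.
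\end{proof}

The Fourier coefficients of a packet are given by
\begin{equation}\label{eq:fourier}
\ip{G_z[a]}{e^{im\cdot y}}=\ell^{d/2}e^{-im\cdot x}\,\hat a(\ell m-\xi/\theta).
\end{equation}
Part (i) of the next lemma is the construction of \cite{DGM}.

\begin{lemma}[Parseval and Bessel bounds]\label{lem:bessel}
\
\begin{enumerate}
\item[(i)] For $u\in L^2(\T)$, $\sum_{z\in Z}|\ip u{g_z}|^2=\|u\|^2$ and $u=\sum_{z\in Z}\ip u{g_z}g_z$.
\item[(ii)] Let $z_\iota$ and $a_\iota$ depend measurably on $\iota$ in a space with measure $\mu$, and let the $a_\iota$ lie in a bounded subset of $\Sch$. Suppose that $\mu\{\iota:\dist(z_\iota,z)\le1\}\lesssim1$ for all $z$. Then
\[
\int|\ip u{G_{z_\iota}[a_\iota]}|^2d\mu\lesssim\|u\|^2,\qquad
\Big\|\int F(\iota)\,G_{z_\iota}[a_\iota]\,d\mu\Big\|^2\lesssim\int|F|^2d\mu .
\]
\item[(iii)] If the $a_z$ lie in a bounded subset of $\Sch$, then $\sum_{z\in Z}\langle\xi\rangle^2|\ip u{G_z[a_z]}|^2\lesssim\|u\|_{H^1_\hbar}^2$.
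\end{enumerate}
\end{lemma}

\begin{proof}
(i) Let $u=\sum_m u_me^{im\cdot y}$. By \eqref{eq:fourier}, for $z=(x,\theta\nu)$,
\begin{equation}\label{eq:dft}
\ip u{g_z}=\ell^{d/2}\sum_mu_m\,\hat\phi(\ell m-\nu)\,e^{im\cdot x}.
\end{equation}
The indices $m$ that contribute are distinct modulo $2\pi/\ell$. Summing the squared modulus over $x$ therefore gives $(2\pi)^d\sum_m|u_m|^2\hat\phi(\ell m-\nu)^2$. Summing over $\nu$ gives $\|u\|^2$, and the expansion follows by polarisation.

(ii) Before periodisation, the inner product of two packets is a unimodular factor times a Schwartz function of $((x-x')/\ell,(\xi-\xi')/\theta)$. Hence, for every $M$,
\begin{equation}\label{eq:gram}
|\ip{G_z[a]}{G_{z'}[a']}|\lesssim(1+\dist(z,z'))^{-M}.
\end{equation}
Schur's test gives the second bound, and the first is its adjoint.

(iii) Use (ii) and the identity $\xi_iG_z[a]=\hbar D_iG_z[a]-\theta G_z[D_ia]$, where $D=-i\partial$.
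\end{proof}

\begin{lemma}[The action of $P_\ell$ on a packet]\label{lem:action}
Let $w$ denote the argument of $a$. There are operators $\mathcal Q_x$ and $\cD_z$, continuous on $\Sch$ uniformly in $z$ and $k$, such that
\begin{align}
P_\ell G_z[a]&=G_z\big[p(z)a-2i\theta\,\xi\cdot\nabla a-\ell(\nabla q_\ell(x)\cdot w)a\big]+\theta^2G_z[\mathcal Q_xa]\label{eq:act2}\\
&=p(z)G_z[a]+\theta\langle\xi\rangle G_z[\cD_za].\label{eq:act1}
\end{align}
\end{lemma}

\begin{proof}
The operator $-\hbar^2\Delta$ replaces $a$ by $|\xi|^2a-2i\theta\xi\cdot\nabla a-\theta^2\Delta a$. By Lemma \ref{lem:smooth} and \eqref{eq:ineq},
\[
q_\ell(x+\ell w)=q_\ell(x)+\ell\nabla q_\ell(x)\cdot w+\theta^2Q_x(w),
\]
where $Q_x$ and all its derivatives are $O(\langle w\rangle^2)$. This gives \eqref{eq:act2} with $\mathcal Q_x:=-\Delta-Q_x$. Then \eqref{eq:act1} follows from $\ell|\nabla q_\ell|\lesssim\theta$.
\end{proof}

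\begin{lemma}[The fine level]\label{lem:fine}
For $u\in H^2(\T)$ and any sequence $(a_z)_{z\in Z}$ of numbers,
\[
\sum_z\lambda_z^2|\ip u{g_z}|^2\lesssim\|P_\ell u\|^2+\theta^2\|u\|^2,\qquad
\Big\|\sum_za_zg_z\Big\|_\theta^2\lesssim\sum_z\lambda_z^2|a_z|^2 .
\]
\end{lemma}

\begin{proof}
By \eqref{eq:act1},
\[
p(z)\ip u{g_z}=\ip{P_\ell u}{g_z}-\theta\langle\xi\rangle\ip u{G_z[\cD_z\phi]}.
\]
The first bound follows from Lemma \ref{lem:bessel} and $\|u\|_{H^1_\hbar}\lesssim\|P_\ell u\|+\|u\|$.

For the second bound, note that $\theta\langle\xi\rangle\lesssim\lambda_z$, because $\langle\xi\rangle\lesssim|p(z)|$ for large $|\xi|$. Apply \eqref{eq:act1} and Lemma \ref{lem:bessel}(ii), and use $\|P-P_\ell\|\lesssim\ell^s\le\theta$.
\end{proof}

We use the basic lemma of additive Schwarz theory in the following form; see \cite{Ne} and \cite[Chapter 2]{TW}.

\begin{lemma}[Stable decompositions]\label{lem:schwarz}
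Let $H$ be a self-adjoint operator, bounded below by a positive constant, with energy norm $\|u\|_H:=\|H^{1/2}u\|$. Let $E$ be a linear map from a Hilbert space $Y$ into the domain of $H^{1/2}$. Suppose that $\|Ey\|_H\lesssim\|y\|_Y$ for all $y$, and that each $u$ in this domain equals $Ey$ for some $y$ with $\|y\|_Y\lesssim\|u\|_H$. Then $EE^*\simeq H^{-1}$.
\end{lemma}

\begin{proof}
Compare
\[
\ip{EE^*F}F^{1/2}=\sup_y\frac{|\ip F{Ey}|}{\|y\|_Y}\qquad\text{with}\qquad\ip{H^{-1}F}F^{1/2}=\sup_u\frac{|\ip Fu|}{\|u\|_H}.\qedhere
\]
\end{proof}

\section{The ray tubes and the proof of Theorem \ref{thm:pde}}\label{sec:rays}

In this section and the next, the scales are those of \eqref{eq:scales}.

\subsection{Properties of the flow}

Let $\Psi_t$ be the flow of the first two equations in \eqref{eq:ray}; it preserves $p$. Define $b$ by $3b=(c_0/2d)^{1/2}$. Since $1+q_\ell\ge3c_0/4$ for large $k$, every point with $|p|\le c_0/4$ satisfies $|\xi|\lesssim1$ and $\max_i|\xi_i|\ge3b$.

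By Lemma \ref{lem:smooth}, $\tau|\nabla q_\ell|\lesssim\tau+\theta\lesssim1$. We can therefore fix $c_1\le1/2$ so small that Property (F1) below holds.

\begin{enumerate}
\item[(F1)] On a trajectory in $\{|p|\le c_0/4\}$, during a time $2t_0$, the momentum $\xi$ changes by at most $b/2$ and $x$ travels a distance at most $1$.
\item[(F2)] For $|t|\le\tau$, the map $\Psi_t$ is Lipschitz with respect to $\dist$, with constant $O(1)$.
\item[(F3)] On $\{|\xi|\lesssim1\}$, and with respect to $\dist$, the flow has speed $O(1/\ell)$ and $p$ has Lipschitz constant $O(\theta)$.
\end{enumerate}

To prove (F2), write the linearised flow in the variables $(x/\ell,\xi/\theta)$. Its coefficients are $2\theta/\ell$ and $(\ell/\theta)\nabla^2q_\ell$, and both are $O(1/\tau)$. Gronwall's inequality then applies. Property (F3) follows from $\ell|\nabla q_\ell|\lesssim\theta$.

We choose $\Lambda$ and then $\epsilon_0$ in Lemma \ref{lem:lower}. After that we take $k_0$ so large that $\Lambda\theta\le c_0/4$.

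\subsection{The ray packets form a frame near the characteristic set}

Let $\mu$ be the measure $\ell^{-1}dt$ on each copy of $[-t_0,t_0]$ in $\cR\times[-t_0,t_0]$.

\begin{lemma}[The rays are evenly spread]\label{lem:upper}
For every $z$, we have $\mu\{(r,t):\dist(z_r(t),z)\le1\}\lesssim1$, with a constant depending on $\epsilon_0$.
\end{lemma}

\begin{proof}
Let $r=(i,x^0,\xi^0)$. By (F1), the $i$th coordinate of $x_r(t)$ moves monotonically, with speed at least $b$, for $|t|\le2t_0$. So each ray spends time $O(\ell)$ within distance $1$ of $z$, and it suffices to show that only $O(1)$ rays come this close.

A ray has length $O(\tau_1)$, so there are $O(1)$ possibilities for $(i,x^0_i)$. Fix one of them, and suppose that $z_r(t)$ and $z_{r'}(t')$ are both within distance $1$ of $z$. Applying $\Psi_{-t}$ and (F2) gives
\[
\dist\big(z_r(0),z_{r'}(t'-t)\big)\lesssim1 .
\]
The two rays start on the same hyperplane, so comparing their $i$th coordinates gives $b|t'-t|\lesssim\ell$. By (F3), $\dist(z_r(0),z_{r'}(0))\lesssim1$. The initial points lie on a grid of spacing $\epsilon_0$ in the metric $\dist$, which proves the lemma.
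\end{proof}

Let $\Gamma$ be the spectral projection of $P_\ell$ onto $[-\theta,\theta]$.

\begin{lemma}[Lower frame bound]\label{lem:lower}
The constants $\Lambda$ and $\epsilon_0$ can be chosen so that, whenever $u=\Gamma u$,
\[
\sum_{r\in\cR}\frac1\ell\int_{|t|\le t_0/2}|\ip u{g_r(t)}|^2dt\ge\frac{\epsilon_0}4\|u\|^2 .
\]
\end{lemma}

\begin{proof}
By Lemma \ref{lem:fine}, $\sum_z\lambda_z^2|\ip u{g_z}|^2\lesssim\theta^2\|u\|^2$. Using also Lemma \ref{lem:bessel}(i), we can fix $\Lambda$ so large that
\[
\sum_{z\in Z'}|\ip u{g_z}|^2\ge\tfrac12\|u\|^2,\qquad Z':=\{z\in Z:|p(z)|\le(\Lambda-1)\theta\}.
\]
Below, $C$ is independent of $\epsilon_0$.

Let $z\in Z'$, and choose $i$ with $|\xi_i|\ge3b$. By (F1), the trajectory through $z$ has $|\xi_i|\ge2b$ for $|t|\le t_0$. It therefore meets a hyperplane $\{x_i\in\tau_1\Z\}$ at a time $-t_z$ with $|t_z|\le\tau_1/(4b)\le t_0/4$.

Round the other coordinates of this intersection point to the grid in the definition of $\cR$. The point moves by at most $C\epsilon_0$, so $p$ changes by at most $C\epsilon_0\theta$. For small $\epsilon_0$ we thus obtain a ray $r(z)\in\cR$. By (F2) and (F3),
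\[
\dist(z_{r(z)}(t),z)\le C\epsilon_0\qquad\text{for }t\in I_z:=[t_z-\epsilon_0\ell,\,t_z+\epsilon_0\ell].
\]
For large $k$ we have $I_z\subset[-t_0/2,t_0/2]$. Distinct points of $Z$ are at distance at least $1$. Hence, if $C\epsilon_0<1/2$, the sets $\{r(z)\}\times I_z$ are disjoint.

Up to a unimodular factor, $g_{z'}$ equals $G_z[a]$ with
\[
a(w)=e^{i(\xi'-\xi)\cdot w/\theta}\,\phi\big(w-(x'-x)/\ell\big).
\]
So, for $t\in I_z$, the packet $g_{r(z)}(t)$ is a unimodular multiple of $g_z+\epsilon_0G_z[a_{z,t}]$, where $a_{z,t}$ lies in a bounded subset of $\Sch$ that is independent of $\epsilon_0$. Apply Lemma \ref{lem:bessel}(ii) to the packets $G_z[a_{z,t}]$, with the measure $dt/|I_z|$ on each $I_z$. This gives
\[
\sum_{z\in Z'}\frac1{2\epsilon_0\ell}\int_{I_z}|\ip u{g_{r(z)}(t)}|^2dt\ge\Big(\frac14-C\epsilon_0^2\Big)\|u\|^2 .
\]
Choose $\epsilon_0$ so small that, in addition, $C\epsilon_0^2\le1/8$.
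\end{proof}

\subsection{The equation along a ray}

Differentiating the definition of a packet and using \eqref{eq:ray}, we find that, for any $a\in\Sch$,
\begin{equation}\label{eq:dt}
i\hbar\partial_t\big(e^{i\alpha_r/\hbar}G_{z_r}[a]\big)
=e^{i\alpha_r/\hbar}G_{z_r}\big[p(z_r)a-2i\theta\,\xi_r\cdot\nabla a-\ell(\nabla q_\ell(x_r)\cdot w)a\big].
\end{equation}
Comparison with \eqref{eq:act2} gives
\begin{equation}\label{eq:beam}
P_\ell\,g_r=i\hbar\partial_tg_r+\gamma\,\tilde g_r,\qquad
\tilde g_r:=(\theta^2/\gamma)\,e^{i\alpha_r/\hbar}G_{z_r}[\mathcal Q_{x_r}\phi].
\end{equation}
By Lemma \ref{lem:upper}, the bounds in Lemma \ref{lem:bessel}(ii) hold for both families $g_r(t)$ and $\tilde g_r(t)$ with the measure $\mu$. We call these the \emph{Bessel bounds}.

For a family $\mathbf a=(a_r)_{r\in\cR}$ of functions in $H_0^1(-t_0,t_0)$, put
\[
E\mathbf a:=\sum_rE_ra_r,\qquad[\mathbf a]^2:=\hbar^2\int|a_r'(t)|^2d\mu .
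\]
Integrating \eqref{eq:beam} by parts, we obtain
\begin{equation}\label{eq:PE}
P_\ell E\mathbf a=\int\big(-i\hbar\,a_r'\,g_r+\gamma\,a_r\,\tilde g_r\big)\,d\mu .
\end{equation}
Since $\gamma t_0\le\hbar$, Poincar\'e's inequality gives $\gamma^2\int|a_r|^2d\mu\lesssim[\mathbf a]^2$. The Bessel bounds and $\|P-P_\ell\|\lesssim\gamma$ then imply that
\begin{equation}\label{eq:Eupper}
\|E\mathbf a\|_\gamma\lesssim[\mathbf a].
\end{equation}

\subsection{Proof of Theorem \ref{thm:pde}}

We apply Lemma \ref{lem:schwarz} with $H=P^2+\gamma^2$. The space $Y$ consists of pairs $((a_z),\mathbf a)$ with $\mathbf a\in X^\cR$, with squared norm $\sum_z\lambda_z^2|a_z|^2+[\mathbf a]^2$. The map sends such a pair to $\sum_za_zg_z+E\mathbf a$, and its product with its adjoint is $\cB$. The map is bounded by Lemma \ref{lem:fine}, \eqref{eq:Eupper}, and $\gamma\lesssim\theta$. It remains to decompose a given $u\in H^2(\T)$.

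\emph{Step 1: the frame operator almost commutes with $P_\ell$.}
Let $\vartheta$ be the continuous piecewise-linear function that equals $1$ on $[-t_0/2,t_0/2]$ and decreases linearly to $0$ at $\pm t_0$. Then $\hbar|\vartheta'|\lesssim\gamma$. For $v\in L^2(\T)$, define
\[
a_r^v(t):=\vartheta(t)\ip v{g_r(t)},\qquad Sv:=E\mathbf a^v .
\]
The operator $S$ is self-adjoint and nonnegative, has norm $O(1)$, and maps into trigonometric polynomials of bounded degree (for fixed $k$). For $v\in H^2$, \eqref{eq:beam} gives
\begin{equation}\label{eq:da}
-i\hbar\,(a_r^v)'=\vartheta\ip{P_\ell v}{g_r}-\gamma\vartheta\ip v{\tilde g_r}-i\hbar\vartheta'\ip v{g_r}.
\end{equation}
Substitute this into \eqref{eq:PE}. The first term of \eqref{eq:da} produces $SP_\ell v$, and each of the other terms carries a factor $O(\gamma)$. The Bessel bounds therefore give
\begin{equation}\label{eq:comm}
\|P_\ell Sv-SP_\ell v\|\lesssim\gamma\|v\|\qquad\text{and}\qquad[\mathbf a^v]\lesssim\|v\|_\gamma .
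\end{equation}

\emph{Step 2: inversion.}
Let $\widetilde S:=S+(I-\Gamma)$. By Lemma \ref{lem:lower} and the triangle inequality for the seminorm $\ip{Sv}v^{1/2}$,
\[
\|\Gamma v\|\lesssim\ip{S\Gamma v}{\Gamma v}^{1/2}\lesssim\ip{Sv}v^{1/2}+\|(I-\Gamma)v\| .
\]
Hence $\widetilde S\simeq I$. Put $v:=\widetilde S^{-1}u$. Then $v=u-Sv+\Gamma v\in H^2$. Since $\Gamma$ commutes with $P_\ell$,
\[
\widetilde SP_\ell v=P_\ell u-(P_\ell S-SP_\ell)v .
\]
Together with \eqref{eq:comm}, this shows that $\|v\|_\gamma\lesssim\|u\|_\gamma$.

\emph{Step 3: the decomposition.}
Let $a_r\in X$ be the nodal interpolant of $a_r^v$, and let $\mathbf e:=\mathbf a^v-\mathbf a$. The standard one-dimensional interpolation estimates give
\[
[\mathbf a]^2+[\mathbf e]^2=[\mathbf a^v]^2,\qquad \int|e_r|^2d\mu\lesssim(\ell/\hbar)^2[\mathbf a^v]^2=\theta^{-2}[\mathbf a^v]^2 .
\]
Write
\[
u=E\mathbf a+u_0,\qquad u_0:=E\mathbf e+(I-\Gamma)v .
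\]
By \eqref{eq:comm} and Step 2, $[\mathbf a]\lesssim\|u\|_\gamma$. By \eqref{eq:Eupper} and the Bessel bounds, $\|E\mathbf e\|_\theta\lesssim[\mathbf a^v]$. By the definition of $\Gamma$, $\|(I-\Gamma)v\|_\theta\lesssim\|P_\ell v\|$. Thus $\|u_0\|_\theta\lesssim\|u\|_\gamma$.

Finally, take $a_z:=\ip{u_0}{g_z}$. Lemmas \ref{lem:bessel}(i) and \ref{lem:fine} show that $u_0=\sum_za_zg_z$ and $\sum_z\lambda_z^2|a_z|^2\lesssim\|u\|_\gamma^2$. \qed

\section{The preconditioner on the discrete level}\label{sec:cost}

\subsection{Restriction to trigonometric polynomials}

Fix a smooth function $\psi_0$ with values in $[0,1]$ that vanishes for $|\omega|_\infty\le1/2$ and equals $1$ for $|\omega|_\infty\ge1$. Let $\psi$ be the Fourier multiplier $\psi_0(m/n)$, so that $I-\Pi=(I-\Pi)\psi$. The operator $I-\psi$ is convolution with a Schwartz function at scale $1/n$. Therefore
\begin{equation}\label{eq:psi}
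\|\psi q-q\psi\|\lesssim n^{-s'}\le\hbar^{s'} .
\end{equation}

\begin{lemma}\label{lem:restrict}
Let $n\ge C_0k$ with $C_0$ large, and let $\hbar^{s'}\le\lambda\le1$. Suppose that $\cB'\simeq(P^2+\lambda^2)^{-1}$. Let $\mathcal E=\mathcal E^*$ satisfy $\|\mathcal E\|\le\hbar$ and involve only Fourier modes with $|m|\lesssim k$. Then
\[
\Pi(\cB'+\mathcal E)|_V\simeq(P_n^2+\lambda^2)^{-1}.
\]
\end{lemma}

\begin{proof}
If $F=(P-i\lambda)u$, then the part of $F$ with $|m|\lesssim k$ has norm $O(\|u\|)$. Hence $|\ip{\mathcal EF}F|\lesssim\hbar\ip{(P^2+\lambda^2)^{-1}F}F$, and we may discard $\mathcal E$.

For large $C_0$, we have $P_0\ge\|q\|_\infty+1$ on the range of $\psi$. So, by \eqref{eq:psi}, for $u\in H^2$ and $v\in V$,
\[
\|\psi u\|\le\|P\psi u\|\lesssim\|u\|_\lambda,\qquad\|\psi v\|\le\|P_n\psi v\|\lesssim\|P_nv\|+\lambda\|v\| .
\]
We now use the identities
\[
P_n\Pi u=\Pi Pu+\Pi q(I-\Pi)\psi u,\qquad Pv=P_nv-(I-\Pi)\psi qv .
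\]
With \eqref{eq:psi}, they give
\[
\|P_n\Pi u\|+\lambda\|\Pi u\|\lesssim\|u\|_\lambda,\qquad\|v\|_\lambda\lesssim\|P_nv\|+\lambda\|v\| .
\]
Apply Lemma \ref{lem:schwarz} with $H=P_n^2+\lambda^2$, $Y=(H^2,\|\cdot\|_\lambda)$, and $E=\Pi$.
\end{proof}

\subsection{Set-up and application}

\begin{lemma}\label{lem:cost}
Let $n\ge C_0k$. There is an operator $B\simeq(P_n^2+\gamma^2)^{-1}$ on $V$ that can be set up with work $O(N)$ in time $O(\log^2N)$, and applied with work $O(N\log N)$ in time $O(\log N)$.
\end{lemma}

\begin{proof}
Let $\mathsf Fu:=(\ip u{g_z})_{z\in Z}$, so that $\mathsf F^*\mathsf F=I$. Then
\[
\cB=\mathsf F^*\big(\mathsf D+\mathsf E\,\mathsf A^{-1}\mathsf E^*\big)\mathsf F .
\]
Here $\mathsf D=\operatorname{diag}(\lambda_z^{-2})$, and $\mathsf A$ is the block-diagonal matrix of the problems \eqref{eq:1d}. The entries of $\mathsf E$ are $\ip{E_ra}{g_z}$, where $a$ runs through the nodal basis of $X$. The norms of $\mathsf E$ and $\mathsf A^{-1}$ are bounded by a fixed power of $k$, and the nonzero rows of $\mathsf E$ have $|\xi|\lesssim1$.

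Fix a large $M$ and a small $\delta>0$. In the rest of the proof, the exponent $C$ depends only on $d$. We construct a matrix $\widetilde{\mathsf E}$, with the same property of its rows, such that $\|\widetilde{\mathsf E}-\mathsf E\|\lesssim\hbar^M$. We then define
\[
B:=\Pi\,\mathsf F^*\big(\mathsf D+\widetilde{\mathsf E}\,\mathsf A^{-1}\widetilde{\mathsf E}^*\big)\mathsf F\big|_V .
\]
For large $M$, Theorem \ref{thm:pde} and Lemma \ref{lem:restrict} give $B\simeq(P_n^2+\gamma^2)^{-1}$. Note here that $\gamma\ge\hbar^{s'}$.

\emph{Sparsity.}
Consider the column belonging to a node $t$ on a ray $r$. By \eqref{eq:gram}, discarding the entries with $\dist(z,z_r(t))>k^\delta$ causes an error $O(\hbar^\infty)$. There are $O(k^d\theta)$ columns, so $O(k^{d+C\delta}\theta)$ entries remain. It suffices to compute each of them up to a sufficiently high power of $\hbar$.

\emph{Ray tracing.}
We list $\cR$ by testing the $O(k^d\theta)$ candidate grid points with $|\xi^0|\lesssim1$. By Lemma \ref{lem:smooth} and induction, the $j$th derivative of $(x_r/\ell,\xi_r/\theta)$ is $O(\ell^{-j})$ for $j\ge1$.

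Write the first two equations of \eqref{eq:ray} in integral form. Replace the integrand by its piecewise-polynomial interpolant of a high fixed degree on a mesh of width $\asymp\ell k^{-\delta}$. The exact ray solves the resulting fixed-point equation up to any prescribed power of $\hbar$. As in the proof of (F2), the vector field has Lipschitz constant $O(1/\tau)$ in the scaled variables. The fixed-point map therefore contracts by a factor $1/2$ in the supremum norm with weight $e^{-C'|t|/\tau}$, for a large constant $C'$.

So $O(\log k)$ Picard iterations suffice. Each consists of evaluations of $\nabla q_\ell$ and a prefix sum, which take linear work and time $O(\log k)$. One more prefix sum gives $\alpha_r$.

\emph{The entries.}
Since $|p(z_r)|\lesssim\theta$, repeated use of \eqref{eq:dt} gives $\|\partial_t^jg_r\|\lesssim\ell^{-j}$. The $t$-integral in an entry can thus be computed by a composite Gauss rule of high fixed order with $O(k^\delta)$ nodes.

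By \eqref{eq:fourier}, $\ip{g_{z'}}{g_z}$ is the trapezoidal sum, with step $\ell$, for
\[
(2\pi)^{-d}\int e^{i\omega\cdot(x-x')/\ell}\,\hat\phi(\omega-\xi'/\theta)\,\hat\phi(\omega-\xi/\theta)\,d\omega .
\]
We need this only when $\dist(z,z')\lesssim k^\delta$, and we take the smallest representative of $x-x'$. By Poisson summation, the sums with steps $\ell$ and $k^{-2\delta}$ both agree with the integral up to $O(\hbar^\infty)$. We use the second sum.

\emph{The cost.}
The work to construct $\widetilde{\mathsf E}$, including sorting its entries by rows, is $O(k^{d+C\delta}\theta)$. Since $\theta\asymp k^{-s/(2+s)}$, this is $O(k^d)$ when $\delta$ is small. The time is $O(\log^2k)$. Only $O(N)$ entries of $\mathsf D$ are needed, and each costs $O(1)$.

By \eqref{eq:dft}, applying $\mathsf F|_V$ or its adjoint amounts to $O((n\ell)^d)$ independent FFTs of size $(2\pi/\ell)^d$. Each problem \eqref{eq:1d} is solved by two prefix sums. Multiplying by $\widetilde{\mathsf E}$ or $\widetilde{\mathsf E}^*$ takes work $O(k^d)$ and time $O(\log k)$.
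\end{proof}

\section{The linear system and the proofs of Theorems \ref{thm:disc} and \ref{thm:two}}

Let $L:=I-Kq$ and $T:=I-P_0K$, acting on $L^2(\T)$. The operators $K$, $T$, $W$, $\Pi$, and $\psi$ are Fourier multipliers, so they commute. Fix $\chi\in C_c^\infty(B_1)$ with $\chi=1$ on $B_{1/2}$. We repeatedly use the elementary bounds
\[
\|P_0g\|+\hbar\|g\|_{H^1_\hbar}\lesssim\|Wg\|,\qquad\|[P_0,\chi]g\|\lesssim\hbar\|g\|_{H^1_\hbar}.
\]

\subsection{The truncated Green's function}

\begin{lemma}\label{lem:K}
We have $\|WK\|\lesssim1$, $\|WT\|\lesssim\hbar$, and $\chi Tq=0$.
\end{lemma}

\begin{proof}
We use the classical bound $\|\chi_2(\hbar\partial)^\beta R_0\chi_1\|\lesssim k$, valid for $|\beta|\le2$ and fixed $\chi_1,\chi_2\in C_c^\infty(\R^d)$; see, e.g., \cite[Theorem 5.20]{GS}. We claim that, for fixed $\kappa_1\in C_c^\infty(B_3)$, the Fourier transform of $\kappa_1(\hbar\partial)^\beta\Phi$ is uniformly $O(k)$.

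To see this, take $\chi_1$ supported in $B_1$ with integral one, and take $\chi_2=1$ on $B_4$. The Fourier transform at $m$ equals
\[
\iint\chi_2(x)\,\kappa_1(x-y)\,\big((\hbar\partial)^\beta\Phi\big)(x-y)\,e^{-im\cdot(x-y)}\chi_1(y)\,dx\,dy .
\]
Expand $\kappa_1$ by Fourier inversion. Each resulting term is a matrix element of $\chi_2(\hbar\partial)^\beta R_0\chi_1$ between plane waves, and the claim follows.

In particular, $\|K\|\lesssim k$. The kernel of $T$ is $-[P_0,\kappa]\Phi$, which is supported in $\{2\le|x|\le3\}$. This gives $\chi Tq=0$. The kernel is $\hbar$ times a sum of terms $\kappa_1(\hbar\partial)^\beta\Phi$ with $|\beta|\le1$, so $\|T\|\lesssim1$. Since $P_0\Phi=0$ away from the origin, the kernel of $P_0T$ is $\hbar^2$ times a sum of such terms with $|\beta|\le2$. So $\|P_0T\|\lesssim\hbar$. Finally, $WK=I-T-i\hbar K$ and $WT=P_0T-i\hbar T$.
\end{proof}

\subsection{Stability at the PDE level}

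\begin{lemma}\label{lem:L}
The operator $L$ is invertible, and $\|L^{-1}g\|\lesssim k\rho\|Wg\|$ for $g\in H^2(\T)$. If \eqref{eq:res} holds and $\Pi e=0$, then
\begin{equation}\label{eq:high}
\|L^{-1}Ke\|\lesssim(k/n)^2\big(1+k\rho\,n^{-s'}\big)\|e\| .
\end{equation}
\end{lemma}

\begin{proof}
Suppose that $Lv=g\in H^2$. The function $y:=\chi g+R_0(qv)$ on $\R^d$ is outgoing. It equals $v$ on $\supp q$, because $K(qv)=R_0(qv)$ on $B_1$. Hence $Py=P_0(\chi g)$, and so $\|y\|_{L^2(B_1)}\lesssim k\rho\|Wg\|$. Interior elliptic regularity then gives $\|P(\chi y)\|\lesssim\rho\|Wg\|$. Now
\[
v=g+K(qy)=g+KP_0(\chi y)-KP(\chi y).
\]
By Lemma \ref{lem:K}, $\|v\|\lesssim k\rho\|Wg\|$. In particular, $L$ is injective. It is a compact perturbation of the identity, so it is invertible.

Let $K_>$ be the part of $K$ with $|m|_\infty>n/4$. By Lemma \ref{lem:K}, $\|K_>\|\lesssim(k/n)^2$, which is small when $C_0$ is large. Thus $y:=(I-K_>q)^{-1}Ke$ exists, and $\|y\|\lesssim(k/n)^2\|e\|$. Applying $\psi$ gives $\psi y=K\psi qy+Ke$, that is,
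\[
L^{-1}Ke=\psi y-L^{-1}K(\psi q-q\psi)y .
\]
The bound \eqref{eq:high} follows from the first part of the lemma, $\|WK\|\lesssim1$, and \eqref{eq:psi}.
\end{proof}

\subsection{Proof of Theorem \ref{thm:disc}}

On $V$ we have $\Pi q=P_0-P_n$, so $A=WT+WKP_n$. The upper bound in \eqref{eq:equiv} now follows from Lemma \ref{lem:K}.

For the lower bound, let $v\in V$ and put
\[
g:=v-K\Pi qv,\qquad e:=(I-\Pi)qv .
\]
Then $Av=Wg$ and $Lv=g-Ke$. From $\psi v=\psi g+K_>\Pi\psi qv$ and \eqref{eq:psi},
\[
\|\psi v\|\lesssim\|Wg\|+(k/n)^2\big(\|\psi v\|+n^{-s'}\|v\|\big).
\]
For large $C_0$ we absorb the term $\|\psi v\|$ on the right. Using \eqref{eq:psi} again,
\begin{equation}\label{eq:e}
\|e\|\le\|\psi qv\|\lesssim\|Av\|+n^{-s'}\|v\| .
\end{equation}
Lemma \ref{lem:L} then gives
\[
\|v\|\lesssim k\rho\|Av\|+(k/n)^2\big(1+k\rho n^{-s'}\big)n^{-s'}\|v\| .
\]
The coefficient of $\|v\|$ on the right is at most $2\eta$. So, if $\eta_0$ is small,
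\begin{equation}\label{eq:L2}
\hbar\|v\|\lesssim\rho\|Av\| .
\end{equation}

Next, $P_nv=P_0g-\Pi Tqv$. Since $\chi Tq=0$, we have $q=\chi P_0Kq$. Therefore
\[
Tqv=\big(TP_0\chi-T[P_0,\chi]\big)Kqv,\qquad\text{and so}\qquad\|Tqv\|\lesssim\hbar\|Kqv\|_{H^1_\hbar}.
\]
We have $\|P_0Kqv\|\lesssim\|v\|$. Since $Kqv=v-g+Ke$, we also have $\|Kqv\|\lesssim\|v\|+k\|Av\|$. Hence $\|P_nv\|\lesssim\|Av\|+\hbar\|v\|$. With \eqref{eq:L2}, this proves \eqref{eq:equiv}.

Finally, let $u_*:=K(qu+f)$. Then $u_*=u$ on $B_1$ and $Lu_*=Kf$. Taking $v=u_n$ above, we obtain
\[
L(u_*-u_n)=K\big((I-\Pi)f+e\big).
\]
Since $\|Au_n\|\lesssim\|f\|$, the bounds \eqref{eq:e} and \eqref{eq:L2} give $\|e\|\lesssim(1+k\rho n^{-s'})\|f\|$. By \eqref{eq:high},
\[
\|u_*-u_n\|\lesssim(k/n)^2\big(1+k\rho n^{-s'}\big)^2\|f\|\le2\eta\,k\rho\|f\| .\qquad\qed
\]

\subsection{Proof of Theorem \ref{thm:two}}\label{sec:cg}

Parts (i) and (ii) follow from Lemma \ref{lem:cost}. For (iii), let $B'$ be any operator with $B'\simeq(P_n^2+\lambda^2)^{-1}$, where $\lambda\ge\hbar$. By \eqref{eq:equiv},
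\[
\Big(\frac{\hbar}{\rho\lambda}\Big)^2(P_n^2+\lambda^2)\lesssim A^*A\lesssim P_n^2+\lambda^2 .
\]
So $B'A^*A$ has condition number $O((\rho\lambda/\hbar)^2)$. The standard CG estimate gives $\|A(u_n-u^j)\|\le\varepsilon\|Au_n\|$ after
\begin{equation}\label{eq:its}
j=O\big(\rho\,(\lambda/\hbar)\log(1/\varepsilon)\big)
\end{equation}
iterations. Then $\|u_n-u^j\|\lesssim\varepsilon k\rho\|f\|$ by \eqref{eq:L2}, and \eqref{eq:err} follows from Theorem \ref{thm:disc}. Now take $B'=B$ and $\lambda=\gamma=\hbar k^\sigma$. \qed

\section{Proof of Theorem \ref{thm:multi}}

Let $\delta>0$ be small. We prove the theorem with $C\delta$ in place of $\delta$, where $C$ depends only on $d$; this is sufficient.

\subsection{The levels}

Choose scales $\ell_0\le\ell_1\le\dots\le\ell_J=\ell$, with $2\pi/\ell_j\in\Z$, such that
\[
\ell_0\asymp\hbar k^{10\delta},\qquad\ell_{j+1}/\ell_j\lesssim k^\delta,\qquad J\le1/\delta .
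\]
Put $\theta_j:=\hbar/\ell_j$ and $\gamma_j:=\max(\hbar,\ell_j^s)$. Then $\gamma_j\le\theta_j$ and $\gamma_J\asymp\gamma$. The results of \S\ref{sec:packets} apply at every level, and we mark the objects of level $j$ with an index $j$. Define
\begin{gather*}
H_j:=P_{\ell_j}^2+\gamma_j^2\simeq P^2+\gamma_j^2,\qquad Z_j(t):=\{z\in Z_j:|p_j(z)|\le t\},\\
D_j:=\sum_{z\in Z_j}\lambda_{j,z}^{-2}\ip\cdot{g^j_z}g^j_z,\qquad
Y_j:=\sum_{z\in Z_j(k^\delta\theta_j)}\ip\cdot{g^j_z}g^j_z .
\end{gather*}
Counting lattice points near a sphere gives
\begin{equation}\label{eq:count}
\#Z_j(t)\lesssim k^dt\qquad\text{for }\theta_j\le t\le c_0/4 .
\end{equation}

\begin{lemma}[Packets away from the characteristic set]\label{lem:off}
For $u\in H^2(\T)$,
\[
\sum_{z\in Z_j\setminus Z_j(k^\delta\theta_j)}\lambda_{j,z}^2|\ip u{g_z^j}|^2\lesssim\|u\|_{\gamma_j}^2 .
\]
Consequently, $\|Y_ju\|_{\gamma_j}\lesssim\|u\|_{\gamma_j}$.
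\end{lemma}

\begin{proof}
We drop the index $j$. For the points $z$ in the sum, $\lambda_z\asymp|p(z)|$ and $\epsilon_z:=\theta\langle\xi\rangle/p(z)$ is $O(k^{-\delta})$. Iterating \eqref{eq:act1} $I$ times gives
\[
p(z)g_z=P_\ell\,G_z\Big[\sum_{i<I}(-\epsilon_z\cD_z)^i\phi\Big]+(-\epsilon_z)^Ip(z)\,G_z[\cD_z^I\phi].
\]
For a large fixed $I$, we have $|\epsilon_z^Ip(z)|\lesssim\hbar\langle\xi\rangle$. By Lemma \ref{lem:bessel}, the sum is therefore $O(\|P_\ell u\|^2+\hbar^2\|u\|_{H^1_\hbar}^2)$, which proves the first bound. The second follows by applying Lemma \ref{lem:fine} to the expansion of $u-Y_ju$.
\end{proof}

\subsection{The recursive preconditioner}

Set $\cB_J:=\cB$, so that $\cB_J\simeq H_J^{-1}$. Suppose that $\cB_{j+1}\simeq H_{j+1}^{-1}$. The spectrum of $\cB_{j+1}H_j$ then lies in an interval $[a_-,a_+]$ with $a_+\asymp1$ and $a_-\asymp(\gamma_j/\gamma_{j+1})^2$. Put
\[
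m_j:=\lceil(a_+/a_-)^{1/2}\rceil\asymp\gamma_{j+1}/\gamma_j\lesssim k^{2\delta}.
\]
Let $1-t\,\pi_j(t)$ be the Chebyshev polynomial of degree $m_j$ for $[a_-,a_+]$, normalised to equal $1$ at $t=0$. Its modulus is at most $1/2$ on $[a_-,a_+]$. Hence
\[
Q_j:=\pi_j(\cB_{j+1}H_j)\,\cB_{j+1}\qquad\text{satisfies}\qquad Q_j\simeq H_j^{-1}.
\]
Define
\[
\cB_j:=D_j+Y_jQ_jY_j .
\]

We claim that $\cB_j\simeq H_j^{-1}$. Apply Lemma \ref{lem:schwarz} to the map $((a_z),v)\mapsto\sum_za_zg^j_z+Y_jv$, with squared norm $\sum_z\lambda_{j,z}^2|a_z|^2+\ip{H_jv}v$. This map is bounded by Lemmas \ref{lem:fine} and \ref{lem:off}. The decomposition
\[
u=\sum_{z\notin Z_j(k^\delta\theta_j)}\ip u{g^j_z}g^j_z+Y_ju
\]
is stable by Lemma \ref{lem:off}. Thus $D_j+Y_jH_j^{-1}Y_j\simeq H_j^{-1}$, which proves the claim.

Since $J$ is bounded, we conclude that $\cB_0\simeq(P^2+\gamma_0^2)^{-1}$.

\subsection{Applying the recursive preconditioner}

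At level $j$ we represent a function $u$ by the vector $\mathsf F_ju:=(\ip u{g^j_z})_{z\in Z_j}$. The operators $\mathsf F_0|_V$ and $D_0$ are applied as in Lemma \ref{lem:cost}. Apart from diagonal matrices and the ray solves of that lemma, we need only the matrices with entries
\[
\ip{g^j_{z'}}{g^j_z},\qquad\ip{P_{\ell_j}g^j_{z'}}{g^j_z},\qquad\ip{g^j_{z'}}{g^{j+1}_z},
\]
and their adjoints, in the region $|\xi|\lesssim1$.

\emph{Sparsity.}
By Lemma \ref{lem:action} and the proof of \eqref{eq:gram}, these entries are $O(\hbar^\infty)$, with rapid decay, when the level-$j$ distance between $z$ and $z'$ exceeds $k^{2\delta}$. We discard all such entries. After rescaling by $\ell_j$, each remaining entry is the integral of a rapidly decreasing smooth function whose width and frequency are $O(k^{C\delta})$. The trapezoidal rule therefore computes it, to any fixed power of $\hbar$, in $O(k^{C\delta})$ operations. The values of $\phi$ that this requires are computed from $\hat\phi$ in the same way. The set-up thus takes work $O(N+k^{d+C\delta})$ and time $O(\log^2N)$.

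\emph{Supports.}
The input to $Q_j$ is supported where $|p_j|\lesssim k^{2\delta}\theta_j$. Multiplication by one of the truncated matrices enlarges the range of $p_j$ on the support by $O(k^{2\delta}\theta_j)$. Here we use Lemma \ref{lem:smooth}, which also gives $|p_j-p_{j+1}|\lesssim\theta_j$. The output of $Y_{j+1}Q_{j+1}Y_{j+1}$, or of the ray solves if $j+1=J$, is supported where $|p_{j+1}|\lesssim k^{2\delta}\theta_{j+1}$, whatever the input.

Applying $Q_j$ takes $m_j\lesssim k^{2\delta}$ steps. So all the vectors that occur in these steps, at levels $j$ and $j+1$, are supported where $|p_j|\lesssim k^{4\delta}\theta_j\lesssim k^{-6\delta}$. By \eqref{eq:count}, one application of $Q_j$ takes work $O(k^{d+C\delta}\theta_j)$ and time $O(m_j\log k)$. This excludes its $m_j$ calls to $Q_{j+1}$, or to the ray solves.

\emph{Truncation errors.}
Expand $\pi_j$ in the Chebyshev polynomials of $[0,a_+]$. By Markov's inequality, $|\pi_j|\lesssim m_j^2$ on this interval, so the coefficients are $O(m_j^2)$. We evaluate the expansion by the three-term recurrence for
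\[
\mathsf X:=I-(2/a_+)\,\mathsf F_j\cB_{j+1}H_j\mathsf F_j^* .
\]
This operator is the identity on the orthogonal complement of the range of $\mathsf F_j$. On that range it is self-adjoint in the $H_j$ inner product, with spectrum in $[-1,1]$.

An error made in one step is propagated by Chebyshev polynomials of the second kind in $\mathsf X$, and these are bounded by $m_j+1$ on $[-1,1]$. The errors are supported where $|\xi|\lesssim1$, so passing to the $H_j$ norm and back costs a factor $O(k)$. Each level therefore amplifies errors by at most a fixed power of $k$.

There are boundedly many levels. So, if the entries are computed accurately enough, the resulting linear map is $\Pi(\cB_0+\mathcal E)|_V$, where $\|\mathcal E\|\le\hbar$ and $\mathcal E$ involves only modes with $|m|\lesssim k$. We average this map with its adjoint, which is applied at the same cost by reversing the computation, and call the result $B'$. Since $\gamma_0\ge\hbar^{s'}$, Lemma \ref{lem:restrict} gives $B'\simeq(P_n^2+\gamma_0^2)^{-1}$.

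\subsection{The total cost}

In one application of $B'$, the operator $Q_j$ is applied $m_0\cdots m_{j-1}\lesssim\gamma_j/\gamma_0$ times. The ray solves are applied $O(\gamma_J/\gamma_0)$ times, each time with work $O(k^{d+C\delta}\theta_J)$. Now
\[
\gamma_j\theta_j=\hbar\max(\theta_j,\ell_j^{s-1})\le\gamma_0 .
\]
Indeed, if $s\ge1$ then the left-hand side is at most $\hbar$. If $s<1$ then it equals $\hbar\ell_j^{s-1}$, which is at most $\ell_0^s$. One application of $B'$ therefore takes
\[
\text{work }\ O\big(N\log N+k^{d+C\delta}\big)\qquad\text{and time }\ O\big((\gamma/\gamma_0)\log N\big).
\]
By \eqref{eq:its} with $\lambda=\gamma_0$, CG reaches \eqref{eq:err} after $O(\rho\,(\gamma_0/\hbar)\log(1/\varepsilon))$ iterations. Finally, $\gamma_0/\hbar\lesssim k^{1-s'+20\delta}$ and $\gamma/\hbar=k^\sigma$. Multiplying these bounds gives Theorem \ref{thm:multi}. \qed

\end{document}
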